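\documentclass[openany]{amsbook}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{chapter}
\numberwithin{section}{chapter}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\Hh}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\hh}{\mathfrak h}
\newcommand{\rem}{\medskip\noindent\textbf{Remark.} }

\begin{document}

\begin{center}
{\LARGE\bfseries Operator Valued Hardy Spaces for $0<p\le1$\\[4pt]
and the Fefferman--Stein Decomposition}

\bigskip Claude. Autonomous unpublished manuscript

\bigskip\textbf{Abstract}
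\end{center}

We study Mei's Hardy spaces of operator valued functions on $\R^n$ in the range $0<p\le1$. The underlying semifinite von Neumann algebra $\M$ is arbitrary, and no constant depends on it. We prove:
\begin{enumerate}
\item[(i)] The $\Hh^1$--$\BMO$ duality theorem extends to all $0<p\le 1$.
\item[(ii)] The column space $\Hh^p_c$ has an atomic decomposition with $\ell^p$ coefficients.
\item[(iii)] The quasi-norm of $\Hh^p_{cr}$ is equivalent to the $L^p$ quasi-norm of the Littlewood--Paley series with random signs. In particular, $\Hh^1_{cr}$ consists exactly of the integrable functions all of whose Mikhlin transforms are integrable.
\item[(iv)] $\BMO_{cr}$ has a decomposition of Fefferman--Stein type. No finite family of Mikhlin multipliers can give one.
\item[(v)] Statement (ii), and statement (iii) for $p=1$, have analogues for non-commutative martingales in any filtration.
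\end{enumerate}

\medskip\noindent{\small\textbf{Key words} Hardy space, BMO, Campanato space, atomic decomposition, Khintchine inequality, Fuglede--Kadison determinant. \textbf{MSC} 46L52, 42B30.}

\chapter*{Introduction}

Fefferman's theorem has two halves \cite{FS}. The first says that $\BMO$ is the dual of $H^1$. It continues to hold below $p=1$, with Lipschitz spaces in place of $\BMO$ \cite{DRS}. The second says that singular integrals cut $H^1$ out of $L^1$; dually, every $\BMO$ function is a sum of singular integrals of bounded functions. Mei \cite{M} proved the first half at $p=1$ for operator valued functions. Here we extend his theorem to $0<p\le1$ and supply the second half.

Earlier work comes from harmonic analysis and from martingale theory. In the former, Mei introduced the column and row spaces $\Hh^p_c$, $\Hh^p_r$ and their mixture $\Hh^p_{cr}$ for $p\ge1$. He proved $(\Hh^1_c)^*=\BMO_c$, deduced an atomic decomposition by duality, and showed that $\Hh^p_{cr}=L^p$ for $1<p<\infty$. Wavelet and Littlewood--Paley descriptions, again for $p\ge1$, are due to Hong and Yin \cite{HY} and to Xia, Xiong and Xu \cite{XXX}. On the other hand, it is known from \cite{HP,NPTV} that the Hilbert transform does not characterize $\Hh^1_{cr}$.

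For martingales, Bekjan, Chen, Perrin and Yin \cite[Problem 3]{BCPY} asked whether the conditioned space $\mathsf h^p_c$ is atomic for $p<1$. Chen, Randrianantoanina and Xu \cite{CRX} obtained a decomposition into algebraic atoms, and from it a weak decomposition into ordinary atoms, with coefficients in $\ell^1$ rather than $\ell^p$. They also described the dual. Interpolation below $p=1$ is treated in \cite{R2}. As for random signs, the Khintchine inequalities \cite{LPP,PR} split a sequence into a column part and a row part, but these parts need not be adapted. For $p>1$ Stein's inequality repairs this. It fails for $p=1$, where Pisier and Xu \cite[Remark 2.9]{PX} describe the unconditional norm only by non-adapted decompositions. We know of no earlier result removing this defect.

Let us state our results. Put $\N=L^\infty(\R^n)\overline\otimes\M$ and $\alpha=n(1/p-1)$. When $p<1$ and $\M$ has no minimal projections, $\Hh^p_c$ carries no nonzero continuous functional. The appropriate dual consists of the bounded right module maps into $L^p(\M)$, and Theorem \ref{dual} identifies it with a Campanato space:
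\[
\mathrm{Hom}_\M(\Hh^p_c,L^p(\M))=\Lambda^\alpha_c\qquad(0<p\le1).
\]
For $p=1$ this is Mei's theorem. For $\M=B(H)$ it describes the ordinary dual for every $p\le 1$. It rests on the atomic decomposition, Theorem \ref{atomic}.

Next let $\Delta_k$ be the Littlewood--Paley operators and $\eps_k$ independent signs. Theorem \ref{rad} says that
\[
\|f\|_{\Hh^p_{cr}}^p\simeq\E\Big\|\sum_k\eps_k\Delta_kf\Big\|_{L^p(\N)}^p\qquad(0<p\le1).
\]
For $1<p<\infty$ this follows from $\Hh^p_{cr}=L^p$, so the formula holds for every $p>0$. The dual statement at $p=1$ is Theorem \ref{fs}:
\[
\BMO_{cr}=\Big\{\sum_k\Delta_kg_k:\ \sum_kg_k^*g_k\in\N,\ \ \sum_kg_kg_k^*\in\N\Big\}.
\]
The point is that one sequence satisfies both bounds. Infinitely many multipliers are needed (Proposition \ref{finite}). For martingales, we answer the question of \cite{BCPY} positively and show that the space $\Hh^1$ of \cite{PX} has the unconditional $L^1$ norm (Theorem \ref{mart}). We do not treat interpolation for $p<1$, or the dependence of the constants on $n$.

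The proofs share one device: the logarithm of the Fuglede--Kadison determinant serves as a potential that pays for stopping times. Telescoping log-determinants are familiar in online optimization \cite{HAK}. Our stopping times are Cuculescu's projections \cite{C}, and we combine their levels by triangular truncation as in \cite{R1}. The passage to functions follows the tent space method of \cite{CMS}.

Chapter 1 fixes the definitions. Chapter 2 contains the determinant estimates and their consequences for martingales. Chapter 3 proves the atomic decomposition and the duality theorem. Chapter 4 deals with random signs and $\BMO_{cr}$.

Throughout, $0<p\le1$. The constants in $\lesssim$ and $\simeq$ depend only on $p$, $n$ and the auxiliary scalar functions that we fix.

\chapter{Preliminaries}

\section{Non-commutative $L^p$ spaces and determinants}

Let $\A$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. Let $S_\A$ be the set of elements of $\A$ whose support has finite trace. We use the following facts from \cite{FK}: $\|\cdot\|_p^p$ is subadditive, and Fatou's lemma and dominated convergence hold for convergence in measure. Put
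\[
\|(x_k)\|_{p,c}=\Big\|\Big(\sum|x_k|^2\Big)^{1/2}\Big\|_p,\qquad\|(x_k)\|_{p,r}=\|(x_k^*)\|_{p,c}.
\]
The first is the $L^p$ quasi-norm of a column matrix. So the same facts apply to square functions, including those defined by integrals.

If $x=xe$ for a projection $e$, then H\"older's inequality gives, for all $\lambda>0$,
\begin{equation}\label{holder}
\|x\|_p^p\le\|x\|_2^p\,\tau(e)^{1-p/2}\le\lambda^p\big(\lambda^{-2}\|x\|_2^2+\tau(e)\big).
\end{equation}
For a positive operator valued $b$, an operator valued $f$ and a scalar $g$, we have the Jensen and Cauchy--Schwarz inequalities
\begin{equation}\label{jensen}
\int_E\tau(b^{p/2})\le|E|^{1-p/2}\,\tau\Big(\Big(\int_Eb\Big)^{p/2}\Big),\qquad\Big|\int gf\Big|^2\le\int|g|^2\int|f|^2 .
\end{equation}

For $x\in S_\A$ define
\[
L(x)=\tau\log(1+|x|^2).
\]
Then $L(x)=L(x^*)$, $L(uxv)\le L(x)$ for contractions $u,v$, and
\begin{equation}\label{levels}
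\sum_{j\in\Z}2^{jp}L(2^{-j}x)\simeq\|x\|_p^p .
\end{equation}
Finitely many elements of $S_\A$ lie in a corner of finite trace. There $\exp\tau\log|\cdot|$ is multiplicative \cite{FuK} and increasing on positive operators. Let $a\ge1$ and $b\ge0$ with $a-1,b\in S_\A$. Multiplicativity and the scalar inequality $1-t\le-\log t$ give
\begin{equation}\label{tele}
\tau\big((a+b)^{-1}b\big)\le\tau\log(a+b)-\tau\log a=L(b^{1/2}a^{-1/2})\le\tau\log(1+b).
\end{equation}
In particular $b\mapsto\tau\log(1+b)$ is subadditive on positive operators. Hence, for scalars $c_i$,
\begin{equation}\label{sub}
L\Big(\sum c_ix_i\Big)\le\max\Big(1,\sum|c_i|^2\Big)\sum L(x_i).
\end{equation}
Finally, for any $b$ in an algebra of finite trace, $z\mapsto\tau\log|1+zb|$ is subharmonic \cite{Br}. Therefore, with normalized measure on the circle,
\begin{equation}\label{brown}
\int_{\mathbb T}\tau\log|1+zb|\,dz\ge0 .
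\end{equation}

\section{Operator valued Hardy spaces}

Fix a semifinite $(\M,\tau)$ and give $\N=L^\infty(\R^n)\overline\otimes\M$ the tensor trace. Let $f(x,y)=P_y*f(x)$ be the Poisson integral of $f\in L^2(\N)$, where $\widehat P_y(\xi)=e^{-y|\xi|}$. Set
\[
S_c(f)(t)^2=\iint_{|x-t|<y}|\nabla f(x,y)|^2y^{1-n}\,dx\,dy,\qquad\|f\|_{\Hh^p_c}=\|S_c(f)\|_p .
\]
By Plancherel's theorem, $\int S_c(f)^2=c_n\int|f|^2$ as operators. Let $\Hh^p_{c0}$ be the space of those $f\in L^2(\N)$ with finite quasi-norm, and let $\Hh^p_c$ be its completion. This is a right $\M$-module. The row spaces are defined by taking adjoints. Let $\Hh^p_{cr}$ be the completion of $\Hh^p_{cr0}=\Hh^p_{c0}+\Hh^p_{r0}$ for
\[
\|f\|_{\Hh^p_{cr}}^p=\inf\big\{\|g\|_{\Hh^p_c}^p+\|h\|_{\Hh^p_r}^p:\ f=g+h,\ g\in\Hh^p_{c0},\ h\in\Hh^p_{r0}\big\}.
\]

Put $\alpha=n(1/p-1)$ and $s=\lfloor\alpha\rfloor$. A \emph{$p$-atom} is a function $a\in L^2(\N)$, supported in a cube $Q$, such that
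\[
\int x^\beta a(x)\,dx=0\quad(|\beta|\le s),\qquad\Big\|\Big(\int|a|^2\Big)^{1/2}\Big\|_{L^p(\M)}\le|Q|^{1/2-1/p}.
\]

\rem For $p=1$ these are the spaces of \cite{M}, and they embed in $L^1(\N)$. Indeed, Mei's simple functions are dense by Theorem \ref{atomic}. Allowing $g$ and $h$ to lie in the completions gives an equivalent mixed norm by Theorem \ref{rad}, because the randomized norm there is majorized by both $\|\cdot\|_{\Hh^1_c}$ and $\|\cdot\|_{\Hh^1_r}$.

\section{Operator valued Campanato spaces}

Let $(h_i)$ be an orthonormal basis of $L^2(Q)$. The column space $L^\infty(\M,L^2_c(Q))$ consists of all $\varphi=\sum h_i\otimes m_i$ such that $\int_Q|\varphi|^2=\sum|m_i|^2$ belongs to $\M$. H\"older's inequality for columns reads
\begin{equation}\label{colh}
\Big\|\int\varphi^*f\Big\|_r\le\Big\|\int|\varphi|^2\Big\|_\M^{1/2}\,\Big\|\Big(\int|f|^2\Big)^{1/2}\Big\|_r\qquad(0<r\le2).
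\end{equation}
Let $P_Q$ be the orthogonal projection of $L^2(Q)$ onto the polynomials of degree at most $s$. We define $\Lambda^\alpha_c$ as the space of all $\varphi$ that lie in $L^\infty(\M,L^2_c(Q))$ for every cube $Q$ and satisfy
\[
\|\varphi\|_{\Lambda^\alpha_c}=\sup_Q|Q|^{-\alpha/n}\Big\|\frac1{|Q|}\int_Q|\varphi-P_Q\varphi|^2\Big\|_\M^{1/2}<\infty,
\]
modulo polynomials of degree at most $s$. Thus $\Lambda^0_c=\BMO_c$. As usual $\BMO_r$ consists of the adjoints, and $\BMO_{cr}=\BMO_c\cap\BMO_r$.

\begin{lemma}\label{cut}
Let $\varphi\in\Lambda^\alpha_c$ and let $Q$ be a cube. There is a compactly supported $\tilde\varphi$ with $\|\tilde\varphi\|_{\Lambda^\alpha_c}\lesssim\|\varphi\|_{\Lambda^\alpha_c}$ that agrees with $\varphi$ on $Q$ up to a polynomial of degree at most $s$.
\end{lemma}

\begin{proof}
We may assume that $|Q|=1$, $\|\varphi\|_{\Lambda^\alpha_c}=1$ and $P_{2Q}\varphi=0$. Put $\tilde\varphi=\zeta\varphi$, where $\zeta$ is smooth, equals $1$ on $Q$, and is supported in $2Q$. Cubes of side at least $1$ are handled by $\int|\tilde\varphi|^2\lesssim1$.

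Let $I$ be a cube of side $r<1$ meeting $2Q$. For $|\beta|\le s$ and $2^jr\lesssim1$, the derivative $\partial^\beta(P_{2^{j+1}I}\varphi-P_{2^jI}\varphi)$ has norm $\lesssim(2^jr)^{\alpha-|\beta|}\lesssim1$ on $I$. Summing over $j$, all derivatives of $P_I\varphi$ have norm $\lesssim\log(2/r)$ on $I$. So $\zeta P_I\varphi$ differs on $I$ from its Taylor polynomial of degree $s$ by $O(r^{s+1}\log(2/r))=O(r^\alpha)$. The remaining term $\zeta(\varphi-P_I\varphi)$ is controlled by the norm of $\varphi$.
\end{proof}

\rem If $\alpha>0$, Campanato's theorem, applied to the scalar functions $\rho(\varphi)$ with $\rho\in\M_*$, shows that $\Lambda^\alpha_c$ is the $\M$-valued H\"older--Zygmund space of order $\alpha$. It then coincides with its row version.

\chapter{Stopping Times and Determinants}

In this chapter $\A_1\subset\dots\subset\A_K$ are von Neumann subalgebras of $\A$ with trace preserving conditional expectations $\E_k$.

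\section{The stopping lemma}

\begin{lemma}\label{stop}
For each $j\in\Z$ let $1=W^j_0\le W^j_1\le\dots\le W^j_K$ with $W^j_k-1\in S_{\A_k}$. Assume that $W^j_K\le2$ for large $j$. Then there are projections $e^j_k\in\A_k$, decreasing in $k$ and increasing in $j$, such that $e^j_0=1$, $e^j_K=1$ for large $j$, and
\[
e^j_k\le2(W^j_k)^{-1},\qquad\sum_j2^{jp}\tau(1-e^{j-1}_K)\lesssim\sum_j2^{jp}\tau\log W^j_K .
\]
\end{lemma}

\begin{proof}
Fix $j$ and omit it from the notation. Following Cuculescu, set
\[
q_0=1,\qquad r_k=1_{(2,\infty)}(q_{k-1}W_kq_{k-1}),\qquad q_k=q_{k-1}-r_k .
\]
Then $\|W_k^{1/2}q_k\|^2\le2$, which means $q_k\le2W_k^{-1}$. Every $r_k$ lies under the support of $W_K-1$, so we may assume that the trace is finite.

Take inverses and logarithms in the relevant corners. The operator $B=q_{k-1}W_Kq_{k-1}$ satisfies $B\ge q_{k-1}W_kq_{k-1}\ge q_k+2r_k$. So its Schur complement $C=(r_kB^{-1}r_k)^{-1}$ satisfies $C\ge2r_k$. Block triangular factorization of $B$ gives
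\[
\tau\log(q_{k-1}W_Kq_{k-1})=\tau\log(q_kW_Kq_k)+\tau\log C\ge\tau\log(q_kW_Kq_k)+\tau(r_k)\log2 .
\]
Summing over $k$, we get $\tau(1-q_K)\log2\le\tau\log W_K$.

Now restore $j$ and put $e^j_k=\bigwedge_{i\ge j}q^i_k$. The last assertion follows from $\tau(1-e^j_K)\le\sum_{i\ge j}\tau(1-q^i_K)$ by summing a geometric series.
\end{proof}

We write $\pi^j_k=e^j_k-e^{j-1}_k$. Note that $\pi^j_k\le1-e^{j-1}_K$.

\begin{proposition}\label{abs}
Let $x=(x_k)_{k\le K}\subset L^2(\A)$ with $b_k=\E_k|x_k|^2\in S_{\A_k}$. Put $\sigma=(\sum b_k)^{1/2}$. Then $x=\sum_{j\in\Z}\sum_{l=1}^Kx^{j,l}$ in $\ell^2(L^2(\A))$, where
\[
x^{j,l}_k=0\quad(k<l),\qquad x^{j,l}_k=x_ke^j_kr^{j,l}\quad(k\ge l)
\]
for some projections $e^j_k\in\A_k$ and $r^{j,l}\in\A_l$, and
\[
\sum_{j,l}2^{jp}\big(4^{-j}\|x^{j,l}\|_2^2+\tau(r^{j,l})\big)\lesssim\|\sigma\|_p^p .
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{stop} to $W^j_k=1+4^{-j}\sum_{l\le k}b_l$. By \eqref{tele},
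\begin{equation}\label{energy}
4^{-j}\sum_k\|x_ke^j_k\|_2^2=4^{-j}\sum_k\tau(e^j_kb_k)\le2\tau\log W^j_K=2L(2^{-j}\sigma).
\end{equation}
In particular $x_ke^j_k\to0$ as $j\to-\infty$, so $x_k=\sum_jx_k\pi^j_k$.

Put $r^{j,l}=e^{j-1}_{l-1}-e^{j-1}_l$. For fixed $j$ these projections are orthogonal, and $\sum_{l\le k}e^j_kr^{j,l}=\pi^j_k$. This gives the decomposition, together with
\[
\sum_l\|x^{j,l}\|_2^2=\sum_k\|x_k\pi^j_k\|_2^2\le\sum_k\|x_ke^j_k\|_2^2,\qquad\sum_l\tau(r^{j,l})=\tau(1-e^{j-1}_K).
\]
Conclude by \eqref{energy}, Lemma \ref{stop} and \eqref{levels}.
\end{proof}

\section{An adapted Khintchine inequality}

The following inequality is the key to the mixed spaces.

\begin{lemma}\label{key}
For $x,d\in S_\A$,
\[
\int_{\mathbb T}L(x+zd)\,dz\ \ge\ L(d)+L\big((1+dd^*)^{-1/2}\,x\,(1+d^*d)^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
We may assume that the trace is finite. Put $V=1+dd^*$ and $W=1+d^*d$. Since $dW^{-1}d^*+V^{-1}=1$, expanding both sides shows that for $|z|=1$,
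\[
1+|x+zd|^2=|X+\bar zY|^2,\qquad X=\begin{pmatrix}W^{1/2}\\V^{-1/2}x\end{pmatrix},\quad Y=\begin{pmatrix}W^{-1/2}d^*x\\0\end{pmatrix}.
\]
The column $u=X|X|^{-1}$ is an isometry. Hence, with $b=u^*Y|X|^{-1}$,
\[
|X+\bar zY|^2\ge|u^*X+\bar zu^*Y|^2=\big|(1+\bar zb)|X|\big|^2 .
\]
Apply $\tau\log$ and integrate. By \eqref{brown}, the mean of $L(x+zd)$ is at least
\[
\tau\log|X|^2=\tau\log(W+x^*V^{-1}x)=L(d)+L(V^{-1/2}xW^{-1/2}).\qedhere
\]
\end{proof}

The basic case of the next result is $D=1$, $\theta_{k,1}=1$, $x_k=d_{k,1}$, $\kappa=1$. It is the Khintchine inequality of \cite{LPP,PR} with an adapted decomposition. The general case will be applied to piecewise polynomials.

\begin{proposition}\label{kh}
Let $d_{k,i}\in S_{\A_k}$ for $1\le k\le K$ and $1\le i\le D$. Let $x_k=\sum_i\theta_{k,i}d_{k,i}$, where the $\theta_{k,i}$ are central in $\A$ and $\sum_i|\theta_{k,i}|^2\le1$. Assume that
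\begin{equation}\label{norming}
\sum_iL(vd_{k,i}w)\le\kappa L(vx_kw)\qquad(v,w\in\A_k).
\end{equation}
Then $d_{k,i}=a_{k,i}+b_{k,i}$ with $a_{k,i},b_{k,i}\in L^2(\A_k)$ and
\begin{equation}\label{kh1}
\|(a_{k,i})\|_{p,c}^p+\|(b_{k,i})\|_{p,r}^p\lesssim\kappa\,\E\Big\|\sum_k\eps_kx_k\Big\|_p^p .
\end{equation}
Moreover,
\begin{equation}\label{kh2}
\|(d_{k,i})\|_{p,c}^p\lesssim\kappa\,\|(x_k)\|_{p,c}^p .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: one level.} Define $V_0=W_0=1$ and
\[
V_k=V_{k-1}+\sum_id_{k,i}W_{k-1}^{-1}d_{k,i}^*,\qquad W_k=W_{k-1}+\sum_id_{k,i}^*V_{k-1}^{-1}d_{k,i}.
\]
These operators belong to $1+S_{\A_k}$. Write $L_k(x)=L(V_k^{-1/2}xW_k^{-1/2})$. This quantity decreases when either weight increases. By Cauchy--Schwarz,
\[
V_k\ge V':=V_{k-1}+x_kW_{k-1}^{-1}x_k^*,\qquad W_k\ge W':=W_{k-1}+x_k^*V_{k-1}^{-1}x_k .
\]
Apply Lemma \ref{key} to $V_{k-1}^{-1/2}xW_{k-1}^{-1/2}$ and $d=V_{k-1}^{-1/2}x_kW_{k-1}^{-1/2}$. The operator $(1+dd^*)^{-1/2}V_{k-1}^{-1/2}$ is a unitary times $V'^{-1/2}$, and similarly on the right. So for every $x\in S_\A$,
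\[
\int_{\mathbb T}L_{k-1}(x+zx_k)\,dz\ge L_{k-1}(x_k)+L_k(x).
\]
Let $z_k$ be independent and uniform on $\mathbb T$, and put $Z=\sum z_kx_k$. Taking $x=\sum_{l>k}z_lx_l$ and summing over $k$, we obtain $\sum_kL_{k-1}(x_k)\le\E L(Z)$.

By multiplicativity, subadditivity and \eqref{norming},
\[
\tau\log W_k-\tau\log W_{k-1}\le\sum_iL_{k-1}(d_{k,i})\le\kappa L_{k-1}(x_k).
\]
The same holds for $V$. Thus $\tau\log V_K$ and $\tau\log W_K$ are both at most $\kappa\E L(Z)$.

\emph{Step 2: all levels.} Let $V^j_k,W^j_k$ be the weights constructed from $2^{-j}d_{k,i}$. Apply Lemma \ref{stop} to $V^j_k+W^j_k-1$. Then $e^j_k\le2(V^j_{k-1})^{-1}$ and $e^j_k\le2(W^j_k)^{-1}$. By \eqref{tele},
\[
4^{-j}\sum_{k,i}\|e^j_kd_{k,i}e^j_k\|_2^2\le4\sum_k\tau\big((W^j_k)^{-1}(W^j_k-W^j_{k-1})\big)\le4\tau\log W^j_K .
\]
Step 1, Lemma \ref{stop} and \eqref{levels} now give
\begin{equation}\label{all}
\sum_j2^{jp}\Big(4^{-j}\sum_{k,i}\|e^j_kd_{k,i}e^j_k\|_2^2+\tau(1-e^{j-1}_K)\Big)\lesssim\kappa\,\E\|Z\|_p^p .
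\end{equation}
In particular $e^j_kd_{k,i}e^j_k\to0$ as $j\to-\infty$. Hence $d_{k,i}=a_{k,i}+b_{k,i}$, where
\[
a_{k,i}=\sum_je^j_kd_{k,i}\pi^j_k,\qquad b_{k,i}=\sum_j\pi^j_kd_{k,i}e^{j-1}_k
\]
are orthogonal series in $L^2(\A_k)$. The column $(e^j_kd_{k,i}\pi^j_k)_{k,i}$ has right support under $1-e^{j-1}_K$. By \eqref{holder} with $\lambda=2^j$, the $p$-th power of its quasi-norm is at most the $j$-th term of \eqref{all}. The rows are treated in the same way. This proves \eqref{kh1} with $z_k$ in place of $\eps_k$.

To return to signs, note that $(z_k)$ and $(z_k\eps_k)$ have the same distribution. Write the real and imaginary parts of each $z_k$ as $\sum_{j\ge1}\pm2^{-j}$. Subadditivity then gives $\E\|Z\|_p^p\le2(2^p-1)^{-1}\E\|\sum\eps_kx_k\|_p^p$.

\emph{Step 3: columns.} Put $U_k=1+\sum_{l\le k}\sum_i|d_{l,i}|^2$ and $U'_k=1+\sum_{l\le k}|x_l|^2$. Then $U'_k\le U_k$, so
\[
\tau\log U_K\le\sum_{k,i}L(d_{k,i}U_{k-1}^{-1/2})\le\kappa\sum_kL\big(x_k(U'_{k-1})^{-1/2}\big)=\kappa\,\tau\log U'_K .
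\]
Apply this to $2^{-j}d_{k,i}$ and use \eqref{levels} to get \eqref{kh2}.
\end{proof}

\section{Consequences for martingales}

Here $\tau$ is finite and $(\A_k)_{k\ge1}$ is any filtration. The space $\mathsf h^p_c$ is the completion of the finite bounded martingales for the quasi-norm
\[
\Big\|\Big(|x_1|^2+\sum_{k\ge1}\E_k|dx_{k+1}|^2\Big)^{1/2}\Big\|_p .
\]
A \emph{$(p,2)_c$-atom} is an $a\in L^2(\A)$ such that $\E_la=0$, $a=ar$ and $\|a\|_2\le\tau(r)^{1/2-1/p}$ for some $l$ and some projection $r\in\A_l$. By \eqref{holder} its quasi-norm is at most $1$. The norm $\|x\|_{\Hh^1}$ of \cite{PX} is the infimum of $\|dy\|_{1,c}+\|dz\|_{1,r}$ over all decompositions $x=y+z$ into \emph{martingales}.

\begin{theorem}\label{mart}
{\rm(i)} Every $x\in\mathsf h^p_c$ is the sum in $\mathsf h^p_c$ of a series $x_1+\sum\lambda_ia_i$, where $x_1\in L^p(\A_1)$, the $a_i$ are $(p,2)_c$-atoms, and
\[
\|x_1\|_p^p+\sum|\lambda_i|^p\lesssim\|x\|_{\mathsf h^p_c}^p .
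\]
{\rm(ii)} For every finite $L^1$-martingale $x$, with universal constants,
\[
\|x\|_{\Hh^1}\simeq\E\Big\|\sum_k\eps_kdx_k\Big\|_1 .
\]
\end{theorem}

\begin{proof}
By density it suffices to consider finite bounded martingales.

(i) Apply Proposition \ref{abs} to $(dx_{k+1})_k$. The sum $\sum_{k\ge l}dx_{k+1}e^j_kr^{j,l}$ is a sum of martingale differences. It is therefore $\|x^{j,l}\|_2\tau(r^{j,l})^{1/p-1/2}$ times an atom. By \eqref{holder}, these coefficients satisfy the required estimate. The series converges in $L^2$, and then in $\mathsf h^p_c$ by Fatou's lemma.

(ii) The inequality $\gtrsim$ follows from \eqref{jensen}. For the other one, Proposition \ref{kh} gives an adapted decomposition $dx_k=a_k+b_k$. The non-commutative L\'epingle--Yor inequality \cite{Q} states that $\|(\E_{k-1}a_k)\|_{1,c}\le2\sqrt2\,\|(a_k)\|_{1,c}$ for adapted sequences. So, with $\E_0=0$, we may take $dy_k=a_k-\E_{k-1}a_k$ and $dz_k=b_k-\E_{k-1}b_k$.
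\end{proof}

\chapter{The Duality between $\Hh^p_c$ and $\Lambda^\alpha_c$}

\section{Tent spaces}

Give $Y=[\sqrt n,2\sqrt n)$ the probability measure $d\mu=dv/(v\log2)$. Let $\A=L^\infty(\R^n\times Y)\overline\otimes\M$. Let $\N_k\subset\N\subset\A$ consist of the functions that are constant on dyadic cubes of side $2^{-k}$, and let $\E_k$ be the conditional expectation onto $\N_k$. Put $\hh=\ell^2(\Z;L^2(\A))$. The tent space $T_c$ consists of all $F\in\hh$ such that
\[
\|F\|_{T_c}=\Big\|\Big(\sum_k\E_k|F_k|^2\Big)^{1/2}\Big\|_p<\infty .
\]

Choose an orthonormal basis $(h_{Q,i})_i$ of $L^2(Q\times Y)$ for every dyadic cube $Q$, and expand $F_k$ using the cubes of side $2^{-k}$. The coefficients $m_{Q,i}\in L^2(\M)$ satisfy
\[
\sum_k\E_k|F_k|^2=\sum_{Q,i}|m_{Q,i}|^2\,1_Q/|Q| .
\]
Call $F$ \emph{simple} if finitely many coefficients are nonzero and they all lie in $S_\M$. Any $F\in T_c$ is a limit of simple elements, simultaneously in $T_c$ and in $\hh$. To see this, keep finitely many coefficients, replace each such $m$ by $m1_{[1/\nu,\nu]}(|m|)$, and use dominated convergence.

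A \emph{tent atom} over a dyadic cube $Q$ of side $2^{-l}$ is an element $A\in\hh$ such that $A_k=0$ for $k<l$, every $A_k$ is supported in $Q\times Y$, and
\[
\Big\|\Big(\sum_k\iint|A_k|^2\,dx\,d\mu\Big)^{1/2}\Big\|_{L^p(\M)}\le|Q|^{1/2-1/p}.
\]
By \eqref{jensen}, $\|A\|_{T_c}\le1$.

\begin{lemma}\label{test}
{\rm(i)} Every simple $F$ is the sum, in $\hh$ and in $T_c$, of a series $\sum\lambda_iA_i$ with tent atoms $A_i$ and $\sum|\lambda_i|^p\lesssim\|F\|_{T_c}^p$.

{\rm(ii)} Let $U$ be a bounded linear map from $\hh$ into the $L^2$ space of a semifinite algebra. If $\|UA\|_p\le1$ for all tent atoms $A$, then $\|UF\|_p\lesssim\|F\|_{T_c}$ for all $F\in T_c$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{abs} to $x=F$. Write $r^{j,l}=\sum_Q1_Q\otimes r_Q$, the sum running over dyadic cubes of side $2^{-l}$. By \eqref{holder}, $x^{j,l}1_Q$ is $\lambda$ times a tent atom, where
\[
\lambda^p\le\|x^{j,l}1_Q\|_2^p\,\big(|Q|\tau(r_Q)\big)^{1-p/2}\le2^{jp}\big(4^{-j}\|x^{j,l}1_Q\|_2^2+|Q|\tau(r_Q)\big).
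\]
Summing gives the estimate in (i), and convergence in $T_c$ follows from Fatou's lemma. Subadditivity and Fatou's lemma give (ii) for simple $F$. Approximation and Fatou's lemma again give it for all $F$.
\end{proof}

Part (ii) applies to square functions, since these are moduli of columns. For $\rho\ge1$ put
\[
\sigma_\rho(F)(t)^2=\sum_k2^{kn}\int_{|u-t|\le\rho2^{-k}}\int_Y|F_k(u,v)|^2\,d\mu(v)\,du .
\]
Fix $\gamma=2n/p+1$. A \emph{kernel operator of size $\delta$} is a map of the form
\[
(\K F)_k(x)=\iint K_k(x,u,v)F_k(u,v)\,du\,d\mu(v),
\]
with scalar kernels satisfying $|K_k(x,u,v)|\le\delta\,2^{kn}(1+2^k|x-u|)^{-\gamma}$.

\begin{lemma}\label{kernel}
For $F\in T_c$ and a kernel operator $\K$ of size $\delta$,
\[
\|\sigma_\rho(F)\|_p\lesssim\rho^{n/p}\|F\|_{T_c},\qquad\|\K F\|_{T_c}+\|\K F\|_{p,c}\lesssim\delta\|F\|_{T_c}.
\]
\end{lemma}

\begin{proof}
Let $A$ be a tent atom over $Q$. Then $\sigma_\rho(A)$ is supported in a set of measure $\lesssim\rho^n|Q|$, and $\int\sigma_\rho(A)^2=c_n\rho^n\sum_k\iint|A_k|^2$. By \eqref{jensen}, $\|\sigma_\rho(A)\|_p^p\lesssim\rho^n$. Lemma \ref{test} gives the first estimate.

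If $x$ and $t$ lie in the same dyadic cube of side $2^{-k}$, Cauchy--Schwarz gives
\[
|(\K F)_k(x)|^2\lesssim\delta^2\sum_{\nu\ge0}2^{-\nu\gamma}\,2^{kn}\int_{|u-t|\le2^{\nu-k}}\int_Y|F_k|^2 .
\]
So both square functions of $\K F$ have squares $\lesssim\delta^2\sum_\nu2^{-\nu\gamma}\sigma_{2^\nu}(F)^2$. The second estimate follows, because $\sum_\nu2^{-\nu\gamma p/2}2^{\nu n}<\infty$.
\end{proof}

\section{The atomic decomposition}

\begin{lemma}\label{atom}
Every $p$-atom $a$ satisfies $\|a\|_{\Hh^p_c}+\|a\|_p\lesssim1$.
\end{lemma}

\begin{proof}
We may assume that $Q$ is the unit cube centered at $0$. Put $m^2=\int|a|^2$, so that $\tau(m^p)\le1$. By \eqref{jensen}, both $\|a\|_p^p$ and $\int_{|t|\le4n}\tau(S_c(a)^p)$ are $\lesssim1$.

Let $|t|>4n$ and $|x-t|<y$. Subtract from $u\mapsto\nabla P_y(x-u)$ its Taylor polynomial of degree $s$ at $0$. The remainder is $O((|t|+y)^{-n-s-2})$ on $Q$. By Cauchy--Schwarz,
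\[
S_c(a)(t)^2\lesssim m^2\int_0^\infty(|t|+y)^{-2(n+s+2)}\,y\,dy\lesssim|t|^{-2(n+s+1)}m^2 .
\]
It remains to note that $p(n+s+1)>n$.
\end{proof}

Choose a real radial $\vartheta\in C_c^\infty(\R^n)$ with $\widehat\vartheta\ne0$ on $\{|\xi|\le8\sqrt n\}$. Define $\psi\in C_c^\infty$ by $\widehat\psi=|\xi|^{2s+2}\widehat\vartheta^{\,2}$, and put $\psi_y=y^{-n}\psi(\cdot/y)$. Set
\[
(\Phi f)_k(x,v)=y\,\partial_yf(x,y)\big|_{y=2^{-k}v},\qquad\Psi F=\sum_k\int_Y\psi_{2^{-k}v}*F_k(\cdot,v)\,d\mu(v).
\]
The Fourier symbol of $\Psi\Phi$ is a nonzero constant. We rescale $\psi$ so that $\Psi\Phi f=f$ on $L^2(\N)$.

\begin{lemma}\label{phipsi}
We have $\|\Phi f\|_{T_c}\lesssim\|f\|_{\Hh^p_c}$ for $f\in\Hh^p_{c0}$, and $\|\Psi F\|_{\Hh^p_c}+\|\Psi F\|_p\lesssim\|F\|_{T_c}$ for $F\in T_c$. In particular $\|f\|_p\lesssim\|f\|_{\Hh^p_c}$.
\end{lemma}

\begin{proof}
Let $Q_k$ be the dyadic cube of side $2^{-k}$ containing $t$. The boxes $Q_k\times2^{-k}Y$ are disjoint and lie in the cone over $t$. This gives the first estimate.

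Plancherel's theorem and Cauchy--Schwarz give the operator inequality $\int|\Psi F|^2\lesssim\sum_k\iint|F_k|^2$. Also $\psi$ has compact support, and its moments up to order $s$ vanish. So $\Psi$ maps each tent atom to a bounded multiple of a $p$-atom. Now use Lemmas \ref{atom} and \ref{test}.
\end{proof}

\begin{theorem}\label{atomic}
Let $0<p\le1$. The space $\Hh^p_c$ consists exactly of the sums in $\Hh^p_c$ of series $\sum\lambda_ia_i$, where the $a_i$ are $p$-atoms and $(\lambda_i)\in\ell^p$. Moreover,
\[
\|f\|_{\Hh^p_c}^p\simeq\inf\sum|\lambda_i|^p,
\]
the infimum being taken over all such representations of $f$.
\end{theorem}

\begin{proof}
One direction is Lemma \ref{atom}. For the other, let $f\in\Hh^p_{c0}$. Write $\Phi f=\sum F^{(\nu)}$ in $T_c$, with $F^{(\nu)}$ simple and $\sum\|F^{(\nu)}\|_{T_c}^p\le2\|\Phi f\|_{T_c}^p$. Decompose each $F^{(\nu)}$ by Lemma \ref{test} and apply $\Psi$. A general $f$ is the sum of a series in $\Hh^p_{c0}$ whose terms have $p$-th powers of quasi-norms summing to at most $2\|f\|_{\Hh^p_c}^p$.
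\end{proof}

Let $L^2_0(Q)$ be the kernel of $P_Q$. Expanding atoms in orthonormal bases, we see that the functions $h\otimes m$, with $h\in L^2_0(Q)$ for some $Q$ and $m\in S_\M$, span a dense subspace of $\Hh^p_c$.

\section{The duality theorem}

Let $\mathrm{Hom}_\M(\Hh^p_c,L^p(\M))$ be the space of bounded linear maps $\ell:\Hh^p_c\to L^p(\M)$ such that $\ell(fm)=\ell(f)m$ for all $m\in\M$.

\begin{theorem}\label{dual}
Let $0<p\le1$ and $\alpha=n(1/p-1)$. For $\varphi\in\Lambda^\alpha_c$, the map
\[
\ell_\varphi(f)=\int\varphi^*f,
\]
defined on the linear span of the $p$-atoms, extends to an element of the space $\mathrm{Hom}_\M(\Hh^p_c,L^p(\M))$. Every element of that space equals $\ell_\varphi$ for a unique $\varphi\in\Lambda^\alpha_c$, and $\|\ell_\varphi\|\simeq\|\varphi\|_{\Lambda^\alpha_c}$.
\end{theorem}

\begin{proof}
(i) By the moment conditions and \eqref{colh}, $\|\ell_\varphi(a)\|_p\le\|\varphi\|_{\Lambda^\alpha_c}$ for every $p$-atom $a$. Let $f$ be a finite combination of atoms. By Lemma \ref{cut} we may replace $\varphi$ by a compactly supported $\tilde\varphi$ without changing $\ell_\varphi(f)$. By \eqref{colh}, the map $F\mapsto\int\tilde\varphi^*\,\Psi F$ is bounded from $\hh$ to $L^2(\M)$. On tent atoms its $L^p$ quasi-norm is $\lesssim\|\varphi\|_{\Lambda^\alpha_c}$. Lemma \ref{test} with $F=\Phi f$ gives
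\[
\|\ell_\varphi(f)\|_p\lesssim\|\varphi\|_{\Lambda^\alpha_c}\|f\|_{\Hh^p_c}.
\]

(ii) Let $\ell\ne0$ be a bounded module map. Fix a cube $Q$ and a real orthonormal basis $(h_i)$ of $L^2_0(Q)$. Put $u_i(m)=\ell(h_i\otimes m)$. By Lemma \ref{atom}, for every finite column with entries in $S_\M$,
\begin{equation}\label{cq}
\Big\|\sum u_i(m_i)\Big\|_p\le C_Q\|(m_i)\|_{p,c},\qquad C_Q\simeq|Q|^{1/p-1/2}\|\ell\| .
\end{equation}
For a projection $e$ of finite trace, consider the row $c=(u_1(e),\dots,u_J(e))$. It satisfies $c=ce$. Write $c=|c^*|w$ in polar form, and let $g=1_{(C_Q,\infty)}(|c^*|)$, which has finite trace. The column $w^*g$ has modulus $g$, and its entries lie in $eS_\M$. So \eqref{cq} and the module property give $\||c^*|g\|_p\le C_Q\|g\|_p$. This forces $g=0$, that is, $\|c\|\le C_Q$.

Moreover $u_i(e')e=u_i(e)$ whenever $e\le e'$. Taking weak* limits along the projections of finite trace, we find $c_i\in\M$ such that
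\[
u_i(m)=c_im\quad(m\in S_\M),\qquad\Big\|\sum c_ic_i^*\Big\|\le C_Q^2 .
\]
Then $\varphi_Q=\sum h_i\otimes c_i^*$ represents $\ell$ on $L^2_0(Q)\otimes S_\M$, and
\[
\Big\|\frac1{|Q|}\int_Q|\varphi_Q|^2\Big\|^{1/2}\lesssim|Q|^{\alpha/n}\|\ell\| .
\]
If $Q\subset Q'$, then $\varphi_{Q'}-\varphi_Q$ annihilates $L^2_0(Q)$. So on $Q$ it is a polynomial of degree at most $s$. Patching along an exhausting sequence of cubes gives $\varphi$ with $\varphi-P_Q\varphi=\varphi_Q$ for every $Q$. Hence $\|\varphi\|_{\Lambda^\alpha_c}\lesssim\|\ell\|$, and $\ell=\ell_\varphi$ by density. Uniqueness holds because $\ell_\varphi=0$ forces $\varphi=P_Q\varphi$ on every $Q$.
\end{proof}

\begin{corollary}\label{scalar}
Suppose that $p=1$, or that $\M=B(H)$ with its usual trace. Then $\varphi\mapsto\tau\circ\ell_\varphi$ identifies $\Lambda^\alpha_c$ with $(\Hh^p_c)^*$. If $p<1$ and $\M$ has no minimal projections, then $(\Hh^p_c)^*=\{0\}$.
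\end{corollary}

\begin{proof}
In the first two cases $\tau$ is bounded on $L^p(\M)$. Conversely, a continuous functional $l$ satisfies $l(h_i\otimes m)=\tau(c_im)$ for some $c_i\in\M$. The bound $\|\sum c_ic_i^*\|\le C_Q^2$ follows from the duality of column spaces if $p=1$, and by testing on columns of rank one if $\M=B(H)$. Finish as in (ii) above.

In the last case, split a projection $e$ of finite trace into $N$ projections of equal trace. This gives $|l(h\otimes e)|\le C_{h,e}N^{1-1/p}\to0$. Such elements $h\otimes e$ span a dense subspace.
\end{proof}

\chapter{Random Signs and the Fefferman--Stein Decomposition}

\section{The equivalence of $\Hh^p_{cr}$ and the randomized $L^p$ space}

Fix a smooth real even function $\omega$, supported in $\{1/2\le|\xi|\le2\}$, with $\sum_k\omega(2^{-k}\xi)=1$ for $\xi\ne0$. Let $\Delta_k$ be the multiplier with symbol $\omega(2^{-k}\xi)$. Put
\[
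\Delta f=(\Delta_kf)_{k\in\Z},\qquad T_\eps=\sum_k\eps_k\Delta_k .
\]
Fix a smooth $\chi$, supported in $\{1/4<|\xi|<4\}$ and equal to $1$ on the support of $\omega$. Let $\Xi$ be the kernel operator that averages $F_k$ over $Y$ and applies the multiplier $\chi(2^{-k}\xi)$. Thus $\Xi\Delta f=\Delta f$.

A \emph{Mikhlin multiplier} is a function $\mm\in C^\infty(\R^n\setminus\{0\})$ such that $|\xi|^{|\beta|}\partial^\beta\mm$ is bounded for every $\beta$. We denote the corresponding operator by $T_\mm$.

\begin{lemma}\label{lp}
For $f\in\Hh^p_{c0}$ and $F\in T_c$,
\[
\|\Delta f\|_{T_c}+\|\Delta f\|_{p,c}\lesssim\|f\|_{\Hh^p_c},\qquad\Big\|\sum_k(\Xi F)_k\Big\|_{\Hh^p_c}\lesssim\|F\|_{T_c}.
\]
Moreover, $T_\mm$ is bounded on $\Hh^p_c$, with a bound depending on finitely many Mikhlin seminorms of $\mm$.
\end{lemma}

\begin{proof}
We have $\Delta f=\K\Phi f$ and $\sum_k(\Xi F)_k=\Psi\K'F$. Here $\K$ and $\K'$ are the kernel operators whose symbols are the dyadic dilates of
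\[
-\frac{\omega(\xi)e^{v|\xi|}}{v|\xi|}\qquad\text{and}\qquad\frac{\chi(\xi)}{\int_Y\widehat\psi(v\xi)\,d\mu(v)} .
\]
Also $T_\mm f=\sum_k(\Xi\K''\Delta f)_k$, where $\K''$ has symbols $\mm(\xi)\chi(2^{-k}\xi)$. Apply Lemmas \ref{kernel} and \ref{phipsi}.
\end{proof}

\begin{theorem}\label{rad}
Let $0<p\le1$.
\begin{enumerate}
\item[(a)] For $f\in\Hh^p_{c0}$, we have $\|f\|_{\Hh^p_c}\simeq\|(\Delta_kf)\|_{p,c}$.
\item[(b)] For $f\in\Hh^p_{cr0}$,
\[
\|f\|_{\Hh^p_{cr}}\simeq\big(\E\|T_\eps f\|_p^p\big)^{1/p}\simeq\sup_\eps\|T_\eps f\|_p .
\]
Hence $f\mapsto(T_\eps f)_\eps$ extends to an isomorphism of $\Hh^p_{cr}$ onto a closed subspace of $L^p(L^\infty(\Omega)\overline\otimes\N)$, where $\Omega=\{-1,1\}^\Z$.
\item[(c)] If $f\in L^2(\N)$ and $\E\|T_\eps f\|_p^p<\infty$, then $\sum_k\Delta_kf$ converges in $\Hh^p_{cr}$.
\end{enumerate}
\end{theorem}

For $p=1$, part (a) is due to Xia, Xiong and Xu \cite{XXX}.

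\begin{proof}
Lemmas \ref{lp} and \ref{phipsi}, with their row versions, give $\sup_\eps\|T_\eps f\|_p\lesssim\|f\|_{\Hh^p_{cr}}$ and one half of (a).

Let $T_r$ be the space of adjoints of elements of $T_c$. Put $T=T_c+T_r$, with
\[
\|F\|_T^p=\inf\{\|A\|_{T_c}^p+\|B\|_{T_r}^p:\ F=A+B\}.
\]
For $F\in\hh$ independent of $v$, put $R(F)^p=\E\|\sum\eps_kF_k\|_p^p$. By \eqref{jensen}, $R(F)$ is at most $\|F\|_{p,c}$, and also at most $\|F\|_{p,r}$. So Lemma \ref{kernel} shows that a kernel operator of size $\delta$ satisfies
\begin{equation}\label{kt}
\|\K F\|_T+R(\K F)\lesssim\delta\|F\|_T .
\end{equation}

Fix an integer $N$ with $(N+1)p>n$, and let $J\ge0$ be an integer to be chosen. Define $\Pi$ as follows. The function $(\Pi F)_k$ is the orthogonal projection of $\int_YF_k\,d\mu$ onto the functions that are polynomials of degree at most $N$ on each dyadic cube of side $2^{-k-J}$. The implied constants below do not depend on $J$.

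\emph{Step 1: piecewise polynomials.} We claim that
\begin{equation}\label{poly}
\|\Pi F\|_T^p\lesssim2^{Jn}R(\Pi F)^p\qquad(F\in T).
\end{equation}
Since $\Pi$ is a kernel operator of finite size, both sides are continuous on $T$. So we may assume that $F$ is simple.

Let $\theta_1,\dots,\theta_D$ be a real basis of the polynomials of degree at most $N$, normalized so that $\sum\theta_i^2\le1$ on $[0,1)^n$. Extend it periodically from that cube, and put $\theta_{k,i}(x)=\theta_i(2^{k+J}x)$. Then
\[
(\Pi F)_k=\sum_i\theta_{k,i}d_{k,i},\qquad d_{k,i}\in S_{\N_{k+J}}.
\]

We check \eqref{norming} for the filtration $(\N_{k+J})_k$ of $\N$. Since $v$ and $w$ are constant on each cube of side $2^{-k-J}$, it suffices to prove that
\[
\sum_iL(c_i)\lesssim\int_{[0,1)^n}L(P(x))\,dx,\qquad P=\sum_i\theta_ic_i,\quad c_i\in S_\M .
\]
Choose points $x_1,\dots,x_D$ in the open unit cube such that the matrix $(\theta_i(x_l))$ is invertible. For $u$ in a small ball about $0$, each $c_i$ is a linear combination of the $P(x_l+u)$ with uniformly bounded coefficients. Apply \eqref{sub} and average over $u$. This proves \eqref{norming} with $\kappa\lesssim1$.

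Proposition \ref{kh} now gives $\Pi F=A+B$, where $A_k=\sum_i\theta_{k,i}a_{k,i}$ and $B_k=\sum_i\theta_{k,i}b_{k,i}$. Define the shifted sequence $A'_{k+J}=A_k$. Since $a_{k,i}$ is constant on cubes of side $2^{-k-J}$,
\[
\|A'\|_{T_c}\le\|(a_{k,i})\|_{p,c}\lesssim R(\Pi F).
\]
Also $\sum_k\E_k|A_k|^2\le\sigma_\rho(A')^2$ with $\rho=2^J\sqrt n$. By Lemma \ref{kernel}, $\|A\|_{T_c}^p\lesssim2^{Jn}R(\Pi F)^p$. The same argument applies to $B^*$, and \eqref{poly} follows.

\emph{Step 2: absorption.} By Taylor's formula on each small cube, $(1-\Pi)\Xi$ is a kernel operator of size $\lesssim2^{-J(N+1)}$. Let $F\in T$ satisfy $F=\Xi F$. Then \eqref{kt} gives
\[
\|F-\Pi F\|_T^p+R(F-\Pi F)^p\lesssim2^{-J(N+1)p}\|F\|_T^p .
\]
Combining this with \eqref{poly}, we get
\[
\|F\|_T^p\lesssim2^{Jn}R(F)^p+2^{J(n-(N+1)p)}\|F\|_T^p .
\]
For a large $J$, depending only on $p$ and $n$, the last term is absorbed. With Lemma \ref{lp} we obtain
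\begin{equation}\label{seq}
\Big\|\sum_kF_k\Big\|_{\Hh^p_{cr}}\lesssim\|F\|_T\lesssim R(F)\qquad(F=\Xi F\in T).
\end{equation}
Taking $F=\Delta f$ proves (b).

For (a), repeat both steps with $T_c$ in place of $T$ and $\|\cdot\|_{p,c}$ in place of $R$. Use \eqref{kh2} instead of \eqref{kh1}.

\emph{Step 3: proof of} (c). Put $X=T_\eps f\in L^p(L^\infty(\Omega)\overline\otimes\N)$. For any $I\subset\Z$, the sum $X_I=\sum_{k\in I}\eps_k\Delta_kf$ is half the difference of two copies of $X$. So its singular numbers satisfy $\mu_t(X_I)\le\mu_{t/2}(X)$. The tails of the series tend to $0$ in $L^2$, and hence in $L^p$ by dominated convergence.

In particular $\Delta_kf\in L^p(\N)$. By the sampling theorem,
\[
\Delta_kf=\sum_\nu h(\cdot-x_\nu)\,\Delta_kf(x_\nu),
\]
where $h$ is a Schwartz function and $(x_\nu)$ is any translate of a sufficiently fine lattice. By Fubini's theorem, some translate satisfies $\sum_\nu\|\Delta_kf(x_\nu)\|_p^p<\infty$. It follows that $(\Delta_kf)_{k\in I}\in T_c$ for every finite $I$. Then \eqref{seq} gives
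\begin{equation}\label{block}
\Big\|\sum_{k\in I}\Delta_kf\Big\|_{\Hh^p_{cr}}\lesssim\|X_I\|_p ,
\end{equation}
and (c) follows.
\end{proof}

\section{The decomposition of $\BMO_{cr}$}

\begin{corollary}\label{h1}
For $f\in L^1(\N)$ the following are equivalent:
\begin{enumerate}
\item[(i)] $f\in\Hh^1_{cr}$;
\item[(ii)] $T_\mm f\in L^1(\N)$ for every Mikhlin multiplier $\mm$;
\item[(iii)] $\sup_K\E\|\sum_{|k|\le K}\eps_k\Delta_kf\|_1<\infty$.
\end{enumerate}
In this case $\sum\eps_k\Delta_kf$ converges in $L^1(\Omega;L^1(\N))$, and the norm of its sum is equivalent to $\|f\|_{\Hh^1_{cr}}$.
\end{corollary}

\begin{proof}
Lemma \ref{lp} shows that (i) implies (ii). The closed graph theorem, applied to $\ell^\infty\ni(c_k)\mapsto\sum c_k\Delta_kf$, shows that (ii) implies (iii).

Assume (iii). The space $L^1(\N)$ has cotype $2$, so it does not contain $c_0$. By \cite{K}, the random series converges. Each $\Delta_k$ is bounded from $L^1(\N)$ to $\Hh^1_c$, because its kernel belongs to the scalar space $H^1$. Therefore \eqref{block}, for finite $I$, extends by density from $L^1\cap L^2$ to $L^1$. So $\sum\Delta_kf$ converges in $\Hh^1_{cr}$. Its sum has the same Fourier transform as $f$ off the origin, and hence equals $f$. The norm equivalence is Theorem \ref{rad}(b).
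\end{proof}

\begin{theorem}\label{fs}
The space $\BMO_{cr}$ consists exactly of the weak* convergent sums $\varphi=\sum_k\Delta_kg_k$, where $g_k\in\N$ and both $\sum g_k^*g_k$ and $\sum g_kg_k^*$ are bounded. Moreover,
\[
\|\varphi\|_{\BMO_{cr}}\simeq\inf\max\Big\{\Big\|\sum g_k^*g_k\Big\|_\N^{1/2},\ \Big\|\sum g_kg_k^*\Big\|_\N^{1/2}\Big\}.
\]
One can take $g_k=\E(\eps_kg)$ for a single $g\in L^\infty(\Omega)\overline\otimes\N$ with $\|g\|\lesssim\|\varphi\|_{\BMO_{cr}}$.
\end{theorem}

\begin{proof}
By Corollary \ref{scalar}, or by \cite{M}, $\BMO_{cr}=(\Hh^1_{cr})^*$. Let $\varphi\in\BMO_{cr}$. By Corollary \ref{h1} and the Hahn--Banach theorem, there is $g\in L^\infty(\Omega)\overline\otimes\N$ with $\|g\|\lesssim\|\varphi\|_{\BMO_{cr}}$ such that, for $f\in\Hh^1_{cr}$,
\[
\langle\varphi,f\rangle=\E\,\tau\!\int g^*\,T_\eps f=\sum_k\tau\!\int(\Delta_kg_k)^*f,\qquad g_k=\E(\eps_kg).
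\]
Bessel's inequality gives $\sum g_k^*g_k\le\E(g^*g)$ and $\sum g_kg_k^*\le\E(gg^*)$.

Conversely, let $(g_k)$ satisfy both bounds. By H\"older's inequality and Lemma \ref{lp}, the series $\sum_k\tau\int g_k^*\Delta_kf$ converges and defines a bounded functional on $\Hh^1_c$ and on $\Hh^1_r$, with the stated estimate.
\end{proof}

\section{Finite families of multipliers}

For scalar functions, the identity and the Riesz transforms are enough in Corollary \ref{h1}(ii). For operator valued functions no finite family is enough. The example below uses triangular truncation in the manner of Haagerup and Pisier \cite{HP}.

\begin{proposition}\label{finite}
Let $\mm_1,\dots,\mm_r$ be Mikhlin multipliers bounded by $1$. Let $\M$ be the algebra of $d\times d$ matrices with its usual trace. Then there is $f\in\Hh^1_{cr}$ such that
\[
\|f\|_1=1,\qquad\max_i\|T_{\mm_i}f\|_1\le2,\qquad\|f\|_{\Hh^1_{cr}}\gtrsim\log d .
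\]
The constant does not depend on $r$ or on the multipliers. Consequently, for $\M=B(\ell^2)$, the space $\sum_iT_{\mm_i}(\N)$ is a proper subspace of $\BMO_{cr}$.
\end{proposition}

\begin{proof}
Let $\mathbf e$ be a unit vector. Choose a sequence of integers $k\to\infty$ along which each $\mm_i(2^k\mathbf e)$ converges, say to $c_i$. Take $k_1<\dots<k_{2d}$ from this sequence, and let $k_1$ and all the gaps tend to infinity. Let $h$ be a Schwartz function with $\|h\|_1=1$ and $\widehat h$ compactly supported. Put
\[
f(x)=\frac{h(x)}d\sum_{a,b=1}^de^{i\xi_{ab}\cdot x}e_{ab},\qquad\xi_{ab}=(2^{k_{2a-1}}+2^{k_{2b}})\mathbf e .
\]
Then $f(x)$ is $h(x)$ times a rank one matrix of norm one, so $\|f\|_1=1$.

Let $k=\max(k_{2a-1},k_{2b})$, so that $\xi_{ab}=2^k(1+o(1))\mathbf e$. The Mikhlin estimates show that $T_\mm$ multiplies the $(a,b)$ entry by $\mm(2^k\mathbf e)$, up to an error $o(1)$ in $L^1$. This is uniform on bounded sets of multipliers. Hence $T_{\mm_i}f=c_if+o(1)$.

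On the other hand, the multiplier $\mm=\sum_b\omega(2^{-k_{2b}}\,\cdot)$ has uniformly bounded Mikhlin seminorms. Up to $o(1)$, it keeps exactly the entries with $a\le b$. By Lemmas \ref{lp} and \ref{phipsi},
\[
\|f\|_{\Hh^1_{cr}}\gtrsim\|T_\mm f\|_1=\frac1d\Big\|\sum_{a\le b}e_{ab}\Big\|_1+o(1).
\]
The singular values of this triangular matrix are comparable to $d/j$ for $1\le j\le d$. This gives the lower bound.

Finally, suppose that $\sum_iT_{\mm_i}(\N)=\BMO_{cr}$ for $\M=B(\ell^2)$. The open mapping theorem and duality would give $\|f\|_{\Hh^1_{cr}}\le C\max_i\|T_{\overline{\mm}_i}f\|_1$. This contradicts the first part, applied to the $\overline{\mm}_i$ with $d$ large.
\end{proof}

\end{document}
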